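\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\F{{\mathbb F}} \def\A{{\mathbb A}} \def\PP{{\mathbb P}}
\def\Q{{\mathbb Q}} \def\Z{{\mathbb Z}} \def\D{{\mathbb D}}
\def\cA{{\mathcal A}} \def\cC{{\mathcal C}} \def\cD{{\mathcal D}}
\def\cE{{\mathcal E}} \def\cF{{\mathcal F}} \def\cG{{\mathcal G}}
\def\cK{{\mathcal K}} \def\cL{{\mathcal L}} \def\cM{{\mathcal M}}
\def\cO{{\mathcal O}} \def\cP{{\mathcal P}} \def\cS{{\mathcal S}}
\def\cT{{\mathcal T}} \def\cZ{{\mathcal Z}}
\def\fd{{\mathfrak d}} \def\fe{{\mathfrak e}} \def\fp{{\mathfrak p}}
\def\fy{{\mathfrak y}} \def\fS{{\mathfrak S}}
\def\pD{{}^{\mathrm p}\!D}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Bs}{Bs}
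\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Irreducible polynomials in arbitrary affine subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11T55, 11N32, 14F20}

\begin{abstract}
Consider any affine subspace, of dimension a positive multiple of $n$, in the set
of monic polynomials of degree $n$ over a fixed finite field of large
characteristic. We show that the M\"obius function has power-saving cancellation
on it, unless a subspace of small codimension arises by composition with a
rational function. A similar statement for the von Mangoldt function removes the
parity problem for such sets. In particular, the Bateman--Horn conjecture holds on
every affine subspace with a positive level of distribution. These results follow
from a theorem on arbitrary linear systems on curves.
\end{abstract}
\maketitle

\section{Introduction}

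The distribution of a set of integers modulo small numbers does not determine how
many primes it contains. This is Selberg's parity problem. It is why the sieve gives
only upper bounds for prime pairs, such as the one behind Romanoff's theorem, or the
bound of Pollack~\cite{Pollack} behind the polynomial analogue due to Shparlinski and
Weingartner~\cite{SW}.

For polynomials over a finite field $\F_q$, many classical questions ask for primes
in a linear family. When $q\to\infty$ and the degree is fixed, they have been
answered in~\cite{BB,BBR,BS,Ent1}, and Entin~\cite{Ent2} has unified such answers in
a theorem on hyperplane sections of curves. When $q$ is large but fixed, particular
families have been treated. Sawin and Shusterman~\cite{SS1,SS2} count twin primes and
prime values of quadratic polynomials when $q$ is large in terms of the odd
characteristic. Sawin~\cite{Sawin} counts primes in short progressions to squarefree
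moduli. Gou, Wang and Xu~\cite{GWX} count prime pairs for all odd $q>10^{200}$. For a
general subspace of polynomials of degree $n$, the bounds of Bienvenu and
L\^e~\cite{BL} and Porritt~\cite{Porritt} give M\"obius cancellation when the
dimension exceeds $(3/4+\varepsilon)n$. We know of no result for general subspaces of
smaller dimension.

Here we treat all subspaces whose dimension is a positive multiple of $n$. Let $p$ be
the characteristic of $\F_q$, and let $\cM_n$ be the affine space of monic polynomials
of degree $n$ in $\F_q[t]$. We write $\mu$ and $\Lambda$ for the M\"obius and von
Mangoldt functions, and put
$$
\Lambda_R(f)=-\sum_{d\mid f,\ \deg d<R}\mu(d)\deg d,
$$
where $d$ is monic. The sum of $\Lambda_R$ over a set depends only on how many of its
elements are divisible by each $d$ of degree less than $R$.

We call an affine subspace of $\cM_n$ \emph{decomposable} if the ratios of its
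elements generate a proper subfield of $\F_q(t)$. Single points are decomposable. So
is the set of even polynomials with $f(0)=1$, on which $\mu$ never changes sign if $p$
is odd. Our first result says that decomposability is the only obstruction to
cancellation.

\begin{theorem}\label{thm1}
For every $0<\eta<1$ there are $\delta>0$, $p_0$ and $n_0$ with the following
property. Let $p\ge p_0$ and $n\ge n_0$. Let $\cA\subseteq\cM_n$ be an affine
subspace which has no decomposable affine subspace of codimension at most $\eta n$.
Then
\begin{equation}\label{eq:mu}
\Bigl|\sum_{f\in\cA}\mu(f)\Bigr|\le q^{-\delta n}\#\cA .
\end{equation}
Suppose also that, for each affine subspace of $\cA$ of codimension at most $\eta n$,
the greatest common divisor of its elements has degree at most $R-\eta n$. Then
\begin{equation}\label{eq:Lambda}
\Bigl|\sum_{f\in\cA}\bigl(\Lambda(f)-\Lambda_R(f)\bigr)\Bigr|\le q^{-\delta n}\#\cA .
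\end{equation}
\end{theorem}

Prime fields are allowed. The condition on $p$ cannot be replaced by a condition on
$q$. Indeed, for odd $p$ the subspace $\{g^p+t: g\in\cM_{n/p}\}$ satisfies the first
hypothesis with $\eta=1/(3p)$, but the discriminant, and hence $\mu$, is constant on
it.

The main term can be evaluated under a hypothesis of the kind used in sieve theory.
Put $|d|=q^{\deg d}$. We say that $\cA$ has \emph{level $\theta$} if it meets at
least $\min\{|d|,q^{\theta n}\}$ residue classes modulo every nonzero polynomial $d$.
For $F\in\F_q[t,x]$ with $r$ irreducible factors, let
$$
\fS(F)=\prod_P\Bigl(1-\frac{\rho(P)}{|P|}\Bigr)\Bigl(1-\frac1{|P|}\Bigr)^{-r},
$$
where $P$ runs over the monic irreducible polynomials, grouped by degree, and
$\rho(P)$ is the number of roots of $F$ modulo $P$.

\begin{theorem}\label{thm2}
For every $0<\theta\le1$ and $D\ge1$ there are $\delta>0$, $p_0$ and $n_0$ with the
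following property. Let $p\ge p_0$ and $n\ge n_0$, and let $\cA\subseteq\cM_n$ be an
affine subspace of level $\theta$. Let $F=F_1\cdots F_r$, where the
$F_i\in\F_q[t,x]$ are irreducible, non-associate and of positive degree in $x$, and
assume that $\deg_xF\le D$ and $\deg_tF\le Dn$. Then $\fS(F)>0$ and
$$
\sum_{\substack{f\in\cA\\ \text{all }F_i(t,f)\text{ irreducible}}}\
\prod_{i=1}^r\deg F_i(t,f)=\fS(F)\,\#\cA\,\bigl(1+O_{\theta,D}(q^{-\delta n})\bigr).
$$
\end{theorem}

Three special cases deserve mention. First, for $F=x$, the number of irreducible
polynomials in $\cA$ is asymptotic to $\#\cA/n$. Thus any positive level is enough,
and no bilinear information is needed. Second, every short interval
$\{f_0+w:\deg w<\theta n\}$ has level $\theta$, and the uniformity in $F$ allows the
substitution $x\mapsto a+mx$ with $\deg a,\deg m=O(n)$. So we obtain prime tuples and
prime values of polynomials in short intervals and in progressions, with $q$ fixed.
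Third, the case $F=x(x+h)$, $\cA=\cM_n$, already known from~\cite{GWX}, replaces
Pollack's constant $8$ in~\cite{SW} by $1+o(1)$. Theorem~\ref{thm2} also counts the
longer tuples which govern higher moments in Romanoff's problem. As $p_0$ grows with
$D$, it does not show that the density in~\cite{SW} has a limit for fixed $q$.

Both theorems come from a result on curves, which is a counterpart for fixed $q$ of
the one in~\cite{Ent2}. Let $Y$ be a disjoint union of smooth projective connected
curves $Y_1,\dots,Y_r$ over $\F_q$, and let $L$ be a line bundle on $Y$ of total
degree $N$. For a section $f$ of $L$, put
$$
\mu_{i,j}(f)=\sum_{\fd\le\dv(f|_{Y_i}),\ \deg\fd=j}\mu(\fd),
$$
the sum being over effective divisors. Let $\cA\subseteq H^0(Y,L)$ be a coset of a
linear subspace $W$. We call $\cA$ \emph{$(\eta,R)$-admissible} if the following hold.
\begin{enumerate}[(i)]
\item The genera of the geometric components of $Y$ add up to at most $N/\eta$. On
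each geometric component, restriction is injective on $W\otimes\overline{\F}_q$, and
there is a point where all $f\in\cA$ take the same nonzero value.
\item Every affine subspace of $\cA$ of codimension at most $\eta N$ has at most
$R-\eta N$ common zeros in $Y(\overline{\F}_q)$.
\item The linear span of every such subspace defines a map from $Y$ to projective
space which is injective on $Y(\overline{\F}_q)$ outside a finite set.
\end{enumerate}

\begin{theorem}\label{thm3}
For every $0<\eta<1$ there are $\delta>0$, $p_0$ and $N_0$ with the following
property. If $p\ge p_0$, $N\ge N_0$, $\cA$ is $(\eta,R)$-admissible and
$j_1+\dots+j_r\ge R$, then
\begin{equation}\label{eq:main}
\Bigl|\sum_{f\in\cA}\ \prod_{i=1}^r\mu_{i,j_i}(f)\Bigr|\le q^{-\delta N}\#\cA .
\end{equation}
\end{theorem}

As in~\cite{Sawin}, we write the sum as a trace on the cohomology of a sheaf built
from the zeros of $f$, and show that the high cohomology vanishes. As
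in~\cite{CDO,SS2}, the source of vanishing is Artin's affine theorem. We apply it in
the space of divisors $\fd$, rather than in the space of sections $f$. This forces
$\fd$ to have many double points, and each of them gains one cohomological degree. The
main work is to show that these double points interact little with the other zeros of
$f$, whatever the linear system. For this we use a general position argument in the
style of Castelnuovo, a Fourier transform, and the K\"unneth formula for nearby
cycles. As in~\cite{GWX}, Betti numbers are bounded by means of equations of bounded
degree. We have not tried to optimize any constant.

\section{The polynomial case}

In this section we deduce Theorems~\ref{thm1} and~\ref{thm2} from
Theorem~\ref{thm3}. Since $q\ge p_0$, a factor $e^{O(n)}$ is harmless next to a saving
$q^{-\delta n}$, provided that $p_0$ is chosen last.

\subsection{Arbitrary subspaces}
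Take $Y=\PP^1$ and $L=\cO(n)$. Condition (i) holds with the point $\infty$, and (iii)
holds by the first hypothesis of Theorem~\ref{thm1}. We have
$$
\Lambda(f)-\Lambda_R(f)=-\sum_{j\ge R}j\,\mu_{1,j}(f),
$$
so~\eqref{eq:Lambda} follows from~\eqref{eq:main}.

Since points are decomposable, $\dim\cA>\eta n$. A subspace of codimension at most
$\eta n/2$ thus has dimension greater than $\eta n/2$, and so has at most
$n-\eta n/2$ common zeros. Hence $\cA$ is $(\eta/2,n)$-admissible. As
$\mu_{1,n}=\mu$ on $\cM_n$, we obtain~\eqref{eq:mu}.

\subsection{Subspaces of positive level}
Here the implied constants depend on $\theta$ and $D$. We assume $p>2D$, so that $F$
is separable in $x$, and we write $F(f)$ for $F(t,f)$. Let $\cA$ be a coset of $W$.
Then $\dim W\ge\theta n$. Put $R=\lfloor\theta n/2\rfloor$.

Let $Y_i$ be the smooth projective model of $F_i=0$. Call a place of $Y_i$ finite if
it is not a pole of $t$. For $f\in\cA$, let $\mu_{i,j}(f)$ be the sum of $\mu(\fd)$
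over the effective divisors of degree $j$, supported at finite places, with
$x\equiv f\pmod\fd$. If $F(f)\ne0$, then by Gauss's lemma the finite zeros of $x-f$
push forward to the divisor of zeros of $F_i(f)$. Therefore
\begin{equation}\label{eq:expand}
\sum_{j_1,\dots,j_r}\ \prod_{i=1}^r\bigl(-j_i\,\mu_{i,j_i}(f)\bigr)
\end{equation}
is $O(n^r)$, and it equals the weight of $f$ in Theorem~\ref{thm2} unless some
$F_i(f)$ is a constant times a proper prime power. We estimate in turn the terms with
$\sum j_i\ge R$, the prime powers, and the terms with $\sum j_i<R$.

\emph{Large divisors.} Choose $h$ so that $W_0=\{w\in W:\deg w<h\}$ has codimension
$\lfloor\theta n/(20D)\rfloor$ in $W$. Split $\cA$ into cosets of $W_0$. Discard a
coset if it contains some $f$ with $|x-f|\le q^{h-1}$ at some infinite place, where
$|t|=q$. At most $D$ cosets are discarded, and they contain all roots of $F$. They
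contribute negligibly to Theorem~\ref{thm2}. If we omit the roots of $F$, they also
contribute negligibly to each term of~\eqref{eq:expand}, as these terms are then
$e^{O(n)}$.

On a remaining coset, the functions $x-f$ are sections of one line bundle, and vanish
as sections exactly at their finite zeros. They all take the same nonzero value at
each infinite place. Their span injects on each geometric component, so
\begin{equation}\label{eq:degs}
\theta n/2\le\dim W_0\le\deg F_i(f)\le N=\deg F(f)\le2Dn .
\end{equation}
The genera add up to at most $D^2n$. So (i) holds with $\eta=\theta/(40D^2)$.

A subspace as in (ii) is a coset of some $W'$ of codimension at most $\theta n/(10D)$
in $W$. By the level condition, the greatest common divisor of $W'$ has degree at most
$\theta n/(10D)$. So there are at most $\theta n/10$ common zeros on $Y$, and (ii)
holds.

For (iii) it suffices to show that the ratios of elements of $W'$ generate $\F_q(t)$,
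since $(x-f)/w$ then determines $x$. Otherwise, by L\"uroth's theorem, they generate
$\F_q(\psi_1/\psi_2)$, with $\psi_1,\psi_2$ coprime polynomials of maximal degree
$s\ge2$. Every $w\in W'$ is then a fixed polynomial times a binary form in
$\psi_1,\psi_2$ of fixed degree at most $n/s$. In particular $s=O(1)$. Let $\Phi$ be
an irreducible binary form of degree $m=\lfloor\theta n/s\rfloor$. Modulo
$\Phi(\psi_1,\psi_2)$, the image of $W'$ has dimension at most $m$, while that of $W$
has dimension $sm$. So $W'$ has codimension at least $\theta n/2-s$, a contradiction.

Theorem~\ref{thm3} now gives a power saving for the terms with $\sum j_i\ge R$.

\emph{Prime powers.} Call $P$ singular if it divides the discriminant or the leading
coefficient of $F$. There are $O(n)$ singular primes. We count the $f$ in the remaining
cosets with $F_i(f)=\alpha P^s$, where $\alpha\in\F_q^\times$ and $s\ge2$. Each value
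is taken at most $D$ times, so singular $P$ and exponents $s>4D/\theta$ contribute
$O(n^2q^{1+\theta n/2})$.

In the other cases $s<p$, and $\deg P\ge\theta^2n/(8D)$ by~\eqref{eq:degs}. Fix
$\alpha$, $s$ and $\deg P$, and consider the scheme of pairs $(f,g)$ with
$F_i(f)=\alpha g^s$ and $g$ monic. A tangent vector $(\dot f,\dot g)$ at $(f,P)$
satisfies
$$
\partial_xF_i(f)\,\dot f=s\alpha P^{s-1}\dot g .
$$
So $P\mid\dot f$, and $\dot f$ determines $\dot g$. By the level condition, all
components through $(f,P)$ have dimension at most $m=\dim W-\theta^2n/(8D)$. By
B\'ezout's theorem, such components contain at most $e^{O(n)}q^m$ rational points in
total. This is negligible.

\emph{Small divisors.} We may sum the terms with $\sum j_i<R$ over all of $\cA$, as
the roots of $F$ contribute at most $e^{O(n)}q^R$. The congruences involved have
moduli of degree less than $\theta n$, modulo which $\cA$ is equidistributed. Hence
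the mean of $\prod\mu_{i,j_i}$ over $\cA$ is the coefficient of $\prod u_i^{j_i}$ in
$$
\Xi(u)=\prod_P\Xi_P(u),\qquad
\Xi_P(u)=\frac1{|P|}\sum_{f\bmod P}\ \prod_{i=1}^r\
\prod_{\substack{\fp\in Y_i,\ \fp\mid P\\ x\equiv f\bmod\fp}}
\bigl(1-u_i^{\deg\fp}\bigr).
$$
We have $\Xi_P(1,\dots,1)=1-\rho(P)/|P|\ge1/2$. If $P$ is not singular, then
$\Xi_P=1-\sum_i\rho_i(P)u_i^{\deg P}/|P|$, where $\rho_i$ counts the roots of $F_i$.

Let $Z_i(u)=\prod(1-(u/q)^{\deg\fp})^{-1}$, the product being over the finite places
of $Y_i$. Put $H=\Xi\prod Z_i(u_i)$. On the polydisc $|u_i|\le q^{1/(4D)}$, the Euler
factors of $H$ are $O(1)$ at singular primes and $1+O(|P|^{-3/2})$ at the others. By
Weil's theorem, $1/Z_i(u)$ is the product of $1-u^{m_i}$ and of $O(n)$ factors
$(1-\alpha u)^{\pm1}$ with $|\alpha|\le q^{-1/2}$. Here $m_i\le D$ is the degree of the
constant field of $Y_i$. So $\Xi$ is holomorphic and bounded by $e^{O(n)}$ on the
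polydisc.

By Cauchy's estimate, we may drop the condition $\sum j_i<R$ with an error
$e^{O(n)}q^{-R/(4D)}$ in the mean. Since each $1/Z_i$ has a simple zero at $1$, the
complete sum is
$$
(-1)^r\frac{\partial^r\,\Xi}{\partial u_1\cdots\partial u_r}(1,\dots,1)
=\lim_{u\to1}\frac{\Xi(u,\dots,u)}{(1-u)^r}.
$$
The factorization above shows that this is at least $e^{-O(n)}$. Finally,
$1-u=\prod_P(1-(u/q)^{\deg P})$, and $\sum_P(r-\rho(P))/|P|$ converges by Weil's
theorem. So the limit equals $\fS(F)$ by Abel's theorem. This proves
Theorem~\ref{thm2}.

\section{Auxiliary results}

From now on $\cA$ is $(\eta,R)$-admissible, and constants depend only on $\eta$. We
take $p$ and $N$ large in terms of $\eta$. Let $k_0=\overline\F_q$, and let $k$ be an
algebraically closed field of infinite transcendence degree over $k_0$. Geometric
objects are taken over $k$. A point is \emph{constant} if it is defined over $k_0$.

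Fix an odd prime $\ell\ne p$. Unless stated otherwise, sheaves are constructible with
coefficients in a finite field $E$ of characteristic $\ell$ containing the $p$-th
roots of unity. We write $\chi(g)$ for the Kummer sheaf of order $2$ attached to a
function $g$, extended by zero, and $\D$ for Verdier duality. A complex \emph{starts in
degree $h$} if its cohomology vanishes in all lower degrees.

\subsection{Bounds for Betti numbers}
Let $\cP$ be the direct image on $\cA$ of the constant sheaf on the universal divisor
of zeros. Its stalk at $f$ is the space of functions on the distinct zeros of $f$. Put
$\cK_j=\bigwedge^j\cP$. The next lemma uses only condition (i).

\begin{lemma}\label{lem-betti}
Let $\nu=\dim\cA$ and $j=\sum j_i$. If $H^h_c(\cA,\cK_j)=0$ for all $h>2\nu-\kappa$,
then the left side of~\eqref{eq:main} is at most $e^{O(N)}q^{\nu-\kappa/2}$.
\end{lemma}

\begin{proof}
Write $\cP=\bigoplus\cP_i$ according to the curves $Y_i$. The summand
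$\bigotimes\bigwedge^{j_i}\cP_i$ of $\cK_j$ is the reduction of the flat
$\Z_\ell$-sheaf defined in the same way. So the corresponding $\Q_\ell$-sheaf $\cK$
satisfies the same vanishing. Its Frobenius trace at $f$ is
$(-1)^j\prod\mu_{i,j_i}(f)$. By Deligne's theorem~\cite{Deligne}, the reciprocal zeros
and poles of its $L$-function have absolute value at most $q^{\nu-\kappa/2}$. It
suffices to show that there are $e^{O(N)}$ of them.

Let $\pi:G\to\cA$ be the group scheme of invertible functions on $\dv f$. Its
geometric fibre has dimension $N$, and is the product of a unipotent group and of a
torus with one factor for each distinct zero. By the K\"unneth formula,
$R^{2N-j}\pi_!\Q_\ell$ has a direct summand with the same stalks as $\cK(j-N)$, and
hence with the same $L$-function. We now use Lieberman's trick. The squaring map of
$G$ is \'etale, and its trace acts on $R^{2N-j}\pi_!\Q_\ell$ as $2^j$, for every $j$.
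So the Leray spectral sequence of $\pi$ degenerates, and it suffices to bound
$\sum_h\dim H^h_c(G,\Q_\ell)$.

Take a divisor $\Delta$ supported at the points in (i), whose degree on each geometric
component is the degree of $L$ there plus twice the genus. By Riemann--Roch,
$H^0(\Delta)$ maps onto the functions on $\dv f$. Hence the scheme
$$
\{(f,u,v,z)\in\cA\times H^0(\Delta)^2\times H^0(L^{-1}(2\Delta)) : uv-1=fz\}
$$
is a bundle of affine spaces over $G$. By Katz~\cite[Theorem~12]{Katz}, the compactly
supported Betti numbers of a subscheme of $\A^m$ cut out by $s$ equations of degree at
most $2$ add up to at most $3\cdot4^{m+s}$. Here $m+s=O(N)$.
\end{proof}

\subsection{Two local lemmas}

\begin{lemma}\label{lem-local}
Let $T$ be a variety, $T^\circ\subseteq T$ an open subset, and $\cL$ a sheaf on
$T^\circ$. For each $b$ in a finite set $I$, let
$\cG_b=\bigotimes_\lambda\chi(u_b+\lambda)$ on $T^\circ\times\A^1$. Here $\lambda$ runs
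over a finite set of functions on $T^\circ$, depending on $b$, which contains $0$ and
has invertible differences. Let $H\subseteq T^\circ\times\A^I$ be cut out by equations
of degree at most one in the $u_b$. Let $\cF$ be the restriction of
$\cL\otimes\bigotimes\cG_b$ to $H$, extended by zero to $T\times\A^I$. Then the stalks
of $\D\cF$ along $T\times\{0\}$ start in degree $-2\dim T-\#I$.
\end{lemma}

\begin{proof}
First suppose that there are no equations, but allow each $\cG_b$ an extra
Artin--Schreier factor $\cL_\psi(\alpha_bu_b)$, with $\alpha_b$ regular on $T^\circ$.
By Noetherian induction, we may assume that $\cL$ is lisse on a smooth irreducible
locally closed set $U$ and zero elsewhere, and we may shrink $U$. Replace $T$ by the
closure of $U$. Let $\cG_b^\vee$ be the same sheaf as $\cG_b$ with $\psi^{-1}$ in place
of $\psi$, extended by zero to $T\times\A^1$.

Recall that a sheaf is $\Psi$-good over $T$ if its nearby cycles commute with all base
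changes. By Orgogozo~\cite[Th\'eor\`eme~2.1]{Org}, every constructible sheaf becomes
$\Psi$-good after a modification of $T$. Duality commutes with proper direct image, so
after shrinking $U$ we may assume that each $\cG_b^\vee$ is $\Psi$-good. By
Illusie~\cite[Theorem~2.3]{Ill}, the external product over $T$ of $\Psi$-good sheaves
is $\Psi$-good, and its nearby cycles are the tensor product of theirs.

Over $U$, the sheaf $\cG_b$ has monodromy $-1$ along disjoint sections. So on
$U\times\A^I$ we have
$$
\D\cF\cong\cL^\vee\otimes\bigotimes\cG_b^\vee\,[2\dim U+2\#I],
$$
and $\D\cF$ is the derived direct image of this complex. To compute its stalk at
$(x,0)$, use the Leray spectral sequence for the map from the strict localization of
$T\times\A^I$ at $(x,0)$ to that of $T$ at $x$. The stalks of the direct image of
$\bigotimes\cG_b^\vee$ under this map are its nearby cycles. They are therefore tensor
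products of the complexes $R\Gamma(\Omega,\cG_b^\vee)$, where $\Omega$ is a Milnor
fibre of $T\times\A^1\to T$ at $(x,0)$.

The scheme $\Omega$ is normal and connected, and contains the point $u_b=0$. A section
of $\cG_b^\vee$ on $\Omega$ vanishes near this point, and hence everywhere. So each
factor starts in degree $1$. The stalk of $\D\cF$ thus starts in degree
$\#I-2\dim U-2\#I$, as required.

Now let $H$ be given by $\sigma_1=\dots=\sigma_e=0$. We apply the first case to
$T^\circ\times\A^e\subseteq T\times\PP^e$ and to the extension by zero $\cF'$ of
$$
\cL\otimes\bigotimes\cG_b\otimes\cL_\psi(\zeta_1\sigma_1+\dots+\zeta_e\sigma_e),
$$
where the $\zeta_i$ are the coordinates of $\A^e$. The derived direct image of $\cF'$
on $T\times\A^I$ is $\cF[-2e]$. Hence $\D\cF$ is the derived direct image of
$(\D\cF')[-2e]$. By proper base change, its stalks along $T\times\{0\}$ start in
degree $-2(\dim T+e)-\#I+2e$.
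\end{proof}

The second lemma is a form of Tougeron's theorem~\cite{Tou}. For a strictly henselian
local ring $(\cO,\mathfrak m)$, let $\cO\{t\}$ be the henselization of $\cO[t]$ at the
origin.

\begin{lemma}\label{lem-tou}
Let $m\ge1$, $g\in\cO\{t\}$ and $Q=mg+tg'$. If
$\widetilde g-g\in Q^2\mathfrak m\,\cO\{t\}$, then an $\cO$-automorphism of the form
$t\mapsto t(1+v)$ takes $t^mg$ to $t^m\widetilde g$.
\end{lemma}

\begin{proof}
Write $\widetilde g=g+Q^2z$ and $(1+v)^mg(t+tv)=g+Qv+v^2H(t,v)$. With $v=Qv_1$, it
suffices to solve $v_1+v_1^2H(t,Qv_1)=z$. Hensel's lemma gives a solution in
$\mathfrak m\,\cO\{t\}$.
\end{proof}

\subsection{Reduction to a stable linear system}
For a space $U$ of sections and an effective divisor $\fe$, let $U(-\fe)$ be the
subspace of sections vanishing on $\fe$. The next lemma is essentially due to St\"ohr
and Voloch~\cite{SV}.

\begin{lemma}\label{lem-jets}
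Let $U\subseteq H^0(Y_k,L)$ be defined over an algebraically closed subfield $k_1$ and
inject on each component. Let $y$ be a point not defined over $k_1$. If
$\dim U>m(N/p+1)$, then $U(-my)$ has codimension $m$ in $U$.
\end{lemma}

\begin{proof}
We have $m\le p$, since $\dim U\le N+1$. Nonzero elements of $U$ have exactly $\dim U$
different orders at $y$, all at most $N$. An integer $i$ is such an order if and only
if the Hasse derivative $\partial^{(i)}$ on $U$ is not a combination of lower ones over
the function field. Suppose that some $i<m$ is not an order. Applying
$\partial^{(h-i)}$ to the relation shows that $h$ is not an order whenever
$p\nmid\binom hi$. So the last digit of every order in base $p$ is less than $i$. This
leaves at most $m(N/p+1)$ orders, a contradiction.
\end{proof}

Let $U\subseteq W\otimes k$ have codimension at most $\eta N/2$. Write $\Bs U$ for its
base divisor and $\iota_U$ for the map from $Y$ to projective space which it defines.
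Condition (iii) gives $\dim W>\eta N$. So the image of each geometric component has
degree at least $\dim U-1\ge\eta N/3$. Put $M=\lceil3/\eta\rceil$. Then $Y$ has at most
$M$ geometric components, and a generic fibre of $\iota_U$ has at most $M$ points. Let
$\cC(U)$ be the set of irreducible curves in $Y\times Y$ on which
$\iota_U(y)=\iota_U(y')$. It has at most $M^2$ elements. Put
$C=\lceil4(1+M^2)/\eta\rceil$.

\begin{lemma}\label{lem-stable}
There is a subspace $W'\subseteq W$ over $\F_q$, of codimension at most $\eta N/4$,
with the following property. If $0\ne U\subseteq W'\otimes k$ has codimension $s$, then
$$
\deg\Bs U-\deg\Bs W'\le Cs,
$$
and if $s<N/C$, then $\cC(U)=\cC(W')$.
\end{lemma}

\begin{proof}
We argue as for the Harder--Narasimhan filtration. Among the subspaces of $W\otimes k$
of codimension at most $\eta N/2$, maximize
$$
\Phi(U)=\deg\Bs U+N\,\#\cC(U)-C\codim U .
$$
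By the choice of $C$, a maximizer has codimension at most $\eta N/4$. For two
maximizers we have $U_1\cap U_2\ne0$, and so
$$
\cC(U_1+U_2)\supseteq\cC(U_1)\cap\cC(U_2),\qquad
\cC(U_1\cap U_2)\supseteq\cC(U_1)\cup\cC(U_2).
$$
Base divisors behave in the same way. Hence
$\Phi(U_1+U_2)+\Phi(U_1\cap U_2)\ge\Phi(U_1)+\Phi(U_2)$, and $U_1\cap U_2$ is a
maximizer. The smallest maximizer $W'$ is preserved by all automorphisms of $k/\F_q$,
so it is defined over $\F_q$. For $s\le\eta N/4$, both claims follow from maximality.
For larger $s$ we have $Cs\ge N$, and there is nothing to prove.
\end{proof}

It suffices to prove~\eqref{eq:main} for each coset of $W'$ in $\cA$. We therefore
change notation. From now on $\cA=a+W$ is such a coset, viewed over $k$. It has at most
$R-\eta N$ common zeros, and its span $V=ka\oplus W$ separates nonconstant points. We
write elements of $V$ as $f=\varepsilon a+w$, and put
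$$
\nu=\dim W\ge3\eta N/4,\qquad B=\Bs W,\qquad\iota=\iota_W .
$$
Fix a nonzero $w_1\in W$ defined over $k_0$. By Lemma~\ref{lem-jets}, $\iota$ is
separable, so it is \'etale onto its image at nonconstant points. On the fibre of
$\iota$ through a nonconstant point, the function $a/w_1$ is injective.

For an effective divisor $\fe$, let $\langle\fe\rangle\subseteq W^*$ be the annihilator
of $W(-B-\fe)$. Lemma~\ref{lem-stable} gives
\begin{equation}\label{eq:stable}
\deg\fe\le C\dim\langle\fe\rangle\qquad(\deg\fe\le N).
\end{equation}
We set
$$
C_1=25C+24M,\qquad c=\Bigl\lfloor\frac{\eta N}{4MC}\Bigr\rfloor,\qquad
\kappa=\Bigl\lfloor\frac c{5C_1}\Bigr\rfloor .
$$
Note that $c\le\nu/(100M)$. We take $p$ and $N$ so large that $2N/p\le\kappa$ and
$2M(N/p+1)<\nu/2$. Let $U\subseteq V$ be defined over $k_1$, and let $y_1,\dots,y_d$ be
algebraically independent over $k_1$. If $m\le2M$ and $\dim U-md\ge\nu/2$, then
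Lemma~\ref{lem-jets} gives
\begin{equation}\label{eq:generic}
\dim U(-my_1-\dots-my_d)=\dim U-md .
\end{equation}

\subsection{Multiple zeros}\label{sec:zeros}
Fix a nonzero $f_0\in V$. To each point $\beta\in Y$, with local parameter $t$, we
attach germs $g_\beta(f)$ and $Q_\beta(f)$ which depend linearly on $f\in V$. At
constant points we make all choices over $k_0$.

We call $\beta$ \emph{special} for $f_0$ if $f_0\in W$ and
$m=\ord_\beta B-\ord_\beta a$ is positive. In this case we write
\begin{equation}\label{eq:special}
f=a\,\bigl(\varepsilon+t^mg_\beta(f)\bigr),\qquad Q_\beta=mg_\beta+tg_\beta' .
\end{equation}
Otherwise we trivialize $L$ near $\beta$ and write
\begin{equation}\label{eq:ordinary}
f=t^sg_\beta(f),\qquad Q_\beta=g_\beta,
\end{equation}
where $s=\ord_\beta\Bs V$. In both cases let $e_\beta=\ord_\beta Q_\beta(f_0)$.

Let $\cS$ be a set of $c$ points on one geometric component, algebraically independent
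over $k_0$. We identify finite sets with reduced divisors. We call a nonzero
$f_0\in V(-2\cS)$ \emph{good} if there is a subset $I\subseteq\cS$ such that
\begin{equation}\label{eq:good}
\#I\ge c-11\kappa,\qquad\ord_bf_0=2\quad(b\in I),\qquad
\sum_{\beta\in\cE}e_\beta\le C_1\kappa .
\end{equation}
Here $\cE$ consists of the points of $B$ and of the multiple zeros of $f_0$ outside
$\iota^{-1}(\iota(I))$.

\begin{lemma}\label{lem-good}
Let $0\ne f_0\in V(-2\cS)$. If the point $[f_0]\in\PP(V)$ has transcendence degree
greater than $\nu-2c-\kappa$ over $k_0(\cS)$, then $f_0$ is good.
\end{lemma}

\begin{proof}
\emph{The points of $B$.} We claim that they contribute less than $2C\kappa$ to the sum
in~\eqref{eq:good}. Otherwise, choose integers $0\le e'_\beta\le e_\beta$ with sum
$2C\kappa$. Let $V_0\subseteq V$ be cut out by the conditions
$\ord_\beta Q_\beta(f)\ge e'_\beta$. It is defined over $k_0$ and contains $f_0$.

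These conditions say that the coefficient of $t^h$ in $g_\beta$ vanishes for each
$h<e'_\beta$, except when $\beta$ is special and $p\mid m+h$. There are at most
$(N+2C\kappa)/p\le\kappa$ exceptions in all. The coefficients, including the
exceptional ones, restrict to functionals on $W$ which span
$\langle\sum e'_\beta\beta\rangle$. By~\eqref{eq:stable}, the codimension of $V_0$ lies
between $\kappa$ and $2C\kappa$. By~\eqref{eq:generic}, $\PP(V_0(-2\cS))$ has dimension
at most $\nu-2c-\kappa$. This contradicts the hypothesis.

\emph{The span of the other multiple zeros.} Let $\fe$ be the part of $\dv f_0$
supported at multiple zeros outside $B$. Let $\cT\supseteq\cS$ be its set of
nonconstant points, and let $d\ge c$ be the transcendence degree of $K=k_0(\cT)$ over
$k_0$. Let $t$ now be a rational function over $k_0$ which is separating on each
component. Choose $y_1,\dots,y_d\in\cT$ such that the $dt(y_m)$ form a basis of
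$\Omega_{K/k_0}$. These points are algebraically independent. Let $\partial_m$ be the
dual derivations of $K$, and put $\fy=\sum y_m$.

The field $K([f_0])$ has transcendence degree greater than $\nu-c-\kappa$ over $k_0$,
and $f_0$ lies in $V(-\fe)$, which is defined over $K$. Hence
$$
\codim_VV(-\fe)\le d+c+\kappa .
$$
On the other hand, each $y_m$ imposes at least one new condition, and the first
$\lfloor\nu/4\rfloor$ of them impose two, by~\eqref{eq:generic}. So this codimension is
at least $d+\min\{d,\lfloor\nu/4\rfloor\}$. Therefore
\begin{equation}\label{eq:span}
d\le c+\kappa,\qquad\dim\langle\fe\rangle\le2d+\kappa .
\end{equation}

\emph{Differentiating the linear relations.} For $y\in\cT$, let $v(y)\in W^*$ be the
functional $w\mapsto(w/w_1)(y)$, and let $v'(y)$, $v''(y)$ be its derivatives with
respect to $t$. We do linear algebra over $K$. We have
$v(y),v'(y)\in\langle\fe\rangle$ and
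$$
\partial_mv(y)=\partial_m(t(y))\,v'(y).
$$
By~\eqref{eq:generic}, the $3d$ vectors $v(y_m)$, $v'(y_m)$, $v''(y_m)$ are independent.
So by~\eqref{eq:span}, the set $J=\{m:v''(y_m)\in\langle\fe\rangle\}$ has at most
$\kappa$ elements.

Suppose that $z=\sum\bigl(\alpha_mv(y_m)+\alpha'_mv'(y_m)\bigr)$ lies in
$\langle\cT\rangle$. Then $\partial_mz\in\langle\fe\rangle$, and so
$\alpha'_mv''(y_m)\in\langle\fe\rangle$. Thus $\alpha'_m=0$ for $m\notin J$. This shows
that $\langle\cT\rangle\cap\langle2\fy\rangle$ has dimension at most $d+\kappa$.
By~\eqref{eq:span}, we get $\dim\langle\cT\rangle\le d+2\kappa$. Choose
$\cT_0\subseteq\cT$ with at most $2\kappa$ elements such that
$\langle\cT\rangle=\langle\fy\rangle+\langle\cT_0\rangle$.

Put $\Pi=\langle\fy\rangle+\langle2\cT_0\rangle$. The images of the $v'(y_m)$ modulo
$\Pi$ span a space of dimension at least $d-4\kappa$. Let $J'$ be the set of $m$ for
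which this image is zero, or spans the same line as the image for another index. Then
$\#J'\le8\kappa$. For $y\in\cT$, write
$$
v(y)=\sum_m\alpha_mv(y_m)+\sum_{\tau\in\cT_0}\alpha_\tau v(\tau).
$$
Applying $\partial_m$ gives
$\partial_m(t(y))\,v'(y)\equiv\alpha_mv'(y_m)\pmod\Pi$. So all the vectors
$\alpha_mv'(y_m)$ lie on one line modulo $\Pi$. Hence
\begin{equation}\label{eq:one}
\alpha_m\ne0\quad\text{for at most one }m\notin J'.
\end{equation}

\emph{Conclusion.} Let $k_1$ be the algebraic closure of the field generated over $k_0$
by $\cT_0$ and by the $y_m$ with $m\in J\cup J'$. Its transcendence degree is at most
$11\kappa$. Let $\fe_1$ be the part of $\fe$ supported at points defined over $k_1$. At
least $d-11\kappa$ of the $y_m$ are algebraically independent over $k_1$.
So~\eqref{eq:generic} and~\eqref{eq:span} give $\dim\langle\fe_1\rangle\le23\kappa$,
and~\eqref{eq:stable} gives $\deg\fe_1\le23C\kappa$.

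Let $y\in\cT$ be a point not defined over $k_1$. It is not a base point of
$U=W(-B-\fe_1)$, so $v(y)\notin\langle\fe_1\rangle$. By~\eqref{eq:one}, $v(y)$ is
congruent modulo $\langle\fe_1\rangle$ to a nonzero multiple of some $v(y_m)$, where
$y_m$ is not defined over $k_1$. Thus $(y,y_m)$ lies on a curve in $\cC(U)$. As
$23\kappa<N/C$, we have $\cC(U)=\cC(W)$, and so $\iota(y)=\iota(y_m)$. It follows that
$\langle3y\rangle=\langle3y_m\rangle$. Since $m\notin J$, the zero of $f_0$ at $y$ is
exactly double.

Let $I$ be the set of points of $\cS$ not defined over $k_1$. Then
$\#I\ge c-11\kappa$. The divisor $\fe-\fe_1$ consists of double points in at most $d$
fibres of $\iota$. Of these fibres, $\#I$ pass through $I$. There are at most
$12\kappa$ others, and they contribute at most $24M\kappa$ to the sum
in~\eqref{eq:good}. So this sum is at most $(2C+23C+24M)\kappa=C_1\kappa$.
\end{proof}

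\section{The vanishing of cohomology}

We show that
\begin{equation}\label{eq:vanish}
H^h_c(\cA,\cK_j)=0\qquad(j\ge R,\ h>2\nu-\kappa).
\end{equation}
As $\kappa\gg N$, Theorem~\ref{thm3} then follows from Lemma~\ref{lem-betti}, once
$p_0$ is large enough.

In this section $Y_1,Y_2,\dots$ denote the geometric components of $Y$. It suffices to
treat one summand $\cK=\bigotimes\bigwedge^{j_i}\cP_i$ of $\cK_j$. There are at most $M$
components and at most $j-\eta N$ common zeros of $\cA$. So we may assume that $j_1$
exceeds the number of common zeros on $Y_1$ by at least $\eta N/M$. We choose $\cS$ on
$Y_1$. Let
$$
Z=\{([f],\fd)\in\PP(V)\times\Sym^{j_1}Y_1:\fd\le\dv f\},
$$
with projections $\pi$ and $\varphi$ to the two factors. The map $\pi$ is finite. We
view $\cA$ as the open set $\varepsilon\ne0$ in $\PP(V)$.

On $\pi^{-1}(\cA)$, take the $j_1$-th exterior power of the sheaf of functions on the
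points of $\fd$. Tensor it with $\pi^*\bigotimes_{i\ge2}\bigwedge^{j_i}\cP_i$, and let
$\cF$ be the extension by zero to $Z$. The stalk of $\cF$ vanishes unless $\fd$ is
reduced. Restricting functions from $\dv f$ to $\fd$ gives an isomorphism
$\cK\to\pi_*\cF$ over $\cA$, as one checks on stalks. Put $\cD=(\D\cF)[-2\nu]$. By
duality, we have to prove that
\begin{equation}\label{eq:dual}
H^h(Z,\cD)=0\qquad(h<\kappa).
\end{equation}
Let $\Gamma\subseteq Z$ be the closed subset where $\fd\ge2\cS$.

\subsection{Stalks at good points}

\begin{lemma}\label{lem-stalk}
If $([f_0],\fd)\in\Gamma$ and $f_0$ is good, then the stalk of $\cD$ at $([f_0],\fd)$
starts in degree $\kappa$.
\end{lemma}

\begin{proof}
Let $I$ and $\cE$ be as in~\eqref{eq:good}. We pull back to $V$ and work on a small
\'etale neighbourhood of $f_0$. There $\cP=\bigoplus\cP_\beta$, where $\cP_\beta$ comes
from the zeros near $\beta$. The part of $\pi_*\cF$ belonging to $\fd$ is a direct sum
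of sheaves
$$
\cG=\bigotimes_\beta\textstyle\bigwedge^{j_\beta}\cP_\beta,
$$
restricted to $\varepsilon\ne0$ and extended by zero. Here $j_\beta=\ord_\beta\fd$ for
$\beta\in Y_1$, so $j_b=2$ for $b\in I$. We must show that the stalk of $\D\cG$ at $f_0$
starts in degree $\kappa-2(\nu+1)$.

\emph{The zeros in the fibres through $I$.} For $b\in I$, let $\cZ_b$ be the set of
zeros of $f_0$ in $\iota^{-1}(\iota(b))$. If $f_0\notin W$, then $\cZ_b=\{b\}$, since
$a/w_1$ is injective on the fibre. If $f_0\in W$, then $\cZ_b$ is the whole fibre, and
all its points are double zeros. At these points we use one local parameter $t$, pulled
back from the image curve. Then for $w\in W$ the germ $w/w_1$ is the same at all of
them.

For $f$ near $f_0$, the function $f/w_1$ has a unique critical point $t=\gamma_y(f)$
near $y\in\cZ_b$. Let $\lambda_y(f)$ be the critical value. By the Morse lemma, the
zeros near $y$ are given by an equation $z^2+\lambda_y=0$. Hence
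$$
\cP_y=E\oplus\chi(\lambda_y),\qquad\textstyle\bigwedge^2\cP_y=\chi(\lambda_y).
$$
For distinct $y,y'\in\cZ_b$, the function $\lambda_y-\lambda_{y'}$ vanishes on $W$. Its
derivative in $\varepsilon$ at $f_0$ is $(a/w_1)(y)-(a/w_1)(y')\ne0$. So it is
$\varepsilon$ times a unit.

\emph{Adding parameters.} We cannot expect to move the $\lambda_y$ inside $V$ without
disturbing the other zeros, so we enlarge $V$. Let $\Sigma$ be the space of tuples
$\sigma=(\sigma_\beta)_{\beta\in\cE}$ of polynomials with $\deg\sigma_\beta<2e_\beta$.
Its dimension is $e\le2C_1\kappa$. On $V\oplus\Sigma$, replace each germ $g_\beta(f)$,
for $\beta\in\cE$, by $g_\beta(f)+\sigma_\beta$. The formulas~\eqref{eq:special}
and~\eqref{eq:ordinary} then define $Q_\beta$ and $\cP_\beta$ near $(f_0,0)$. The
functions $\gamma_y$ and $\lambda_y$ do not depend on $\sigma$. Every zero outside
$\cE$ and the sets $\cZ_b$ is simple, so its sheaf $\cP_\beta$ is constant. In this way
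$\cG$ becomes the restriction to $\sigma=0$ of a sheaf on a neighbourhood of $(f_0,0)$
in $V\oplus\Sigma$.

Let $\cO$ be the strictly local ring of $V\oplus\Sigma$ at $(f_0,0)$. Consider the map
of free $\cO$-modules
$$
(W\oplus\Sigma)\otimes\cO\longrightarrow
\bigoplus_{b\in I}\cO\{t\}\Big/\prod_{y\in\cZ_b}(t-\gamma_y)^2\ \oplus\
\bigoplus_{\beta\in\cE}\cO\{t\}/Q_\beta^2,
$$
given by the germs $w/w_1$ and $g_\beta(w)+\sigma_\beta$. At the closed point, $W$ maps
onto the first sum by~\eqref{eq:generic}, while $\Sigma$ maps to zero in the first sum
and onto the second. So the map is surjective. For $b\in I$, choose $\xi_b$ whose image
is $1$ in the summand indexed by $b$ and $0$ in all other summands.

\emph{A change of coordinates.} At $(f_0,0)$, the value $d\lambda_{b'}(\xi_b)$ is $1$
if $b=b'$ and $0$ otherwise. So the equations $\lambda_b=0$, $b\in I$, define a smooth
variety $T$ of dimension $\nu+1+e-\#I$, and the map
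$$
T\times\A^I\to V\oplus\Sigma,\qquad(x,u)\mapsto x+\sum_{b\in I}u_b\,\xi_b(x)
$$
is \'etale at the base point. In these coordinates $\varepsilon$ does not depend on $u$,
and $\sigma$ has degree at most one in $u$. By the choice of $\xi_b$, the critical
points $\gamma_y$ do not depend on $u$, and
$$
\lambda_y(x,u)=\lambda_y(x)+u_b\qquad(y\in\cZ_b).
$$

For $\beta\in\cE$, the germ $g_\beta(x,u)-g_\beta(x)$ is $Q_\beta(x)^2$ times an element
of the ideal generated by the $u_b$. If $\beta$ is not special, then $g_\beta$ is only
multiplied by a unit. If $\beta$ is special, then Lemma~\ref{lem-tou} gives a change of
parameter taking $\varepsilon+t^mg_\beta(x)$ to $\varepsilon+t^mg_\beta(x,u)$. It fixes
the point $t=0$, so it multiplies $a$ by a unit. In both cases the finite scheme of
zeros near $\beta$ is pulled back from $T$, and hence so is $\cP_\beta$.

Thus, \'etale locally, $\cG$ is a direct sum of sheaves as in Lemma~\ref{lem-local}.
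Here $T^\circ$ is given by $\varepsilon\ne0$ and $H$ by $\sigma=0$. Each $\cG_b$ has the
factor $\chi(u_b)$ because $j_b=2$. So the stalk of $\D\cG$ starts in degree
$$
-2\dim T-\#I=-2(\nu+1)+\#I-2e .
$$
Finally, $\#I-2e\ge c-11\kappa-4C_1\kappa\ge\kappa$.
\end{proof}

\subsection{The weak Lefschetz argument}
We use the perverse $t$-structure and three standard facts about a complex in
$\pD^{\ge m}$; see~\cite[Sections~2.2 and~4.1]{BBD}.
\begin{enumerate}[(a)]
\item On an affine variety, its compactly supported cohomology starts in degree $m$
(Artin's theorem).
\item Its restriction to a closed set locally defined by one equation lies in
$\pD^{\ge m-1}$.
\item Its cohomology with supports in a closed set of dimension $s$ starts in degree
$m-s$.
\end{enumerate}

Imposing the condition $\fd\ge2\cS$ one point at a time gives a chain
$$
\Sym^{j_1}Y_1=S_0\supset S_1\supset\dots\supset S_{2c},\qquad
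\Gamma=\varphi^{-1}(S_{2c}).
$$
Each $S_{m+1}$ is a Cartier divisor in $S_m$. The complement $S_m\setminus S_{m+1}$ is a
symmetric power of an affine curve, so it is affine.

\emph{Restriction to $\Gamma$.} Let $\fd$ be reduced, and suppose that $\fd\le\dv f$ for
some $f\in\cA$. The points of $\fd$ lying in $B$ are common zeros of $\cA$. So at least
$\eta N/M$ points of $\fd$ lie outside $B$. By~\eqref{eq:stable}, the set of such $f$
has dimension at most $\nu-4c$.

It follows that $R^h\varphi_*\cF=0$ for $h>2(\nu-4c)$. Also, the support of
$R^h\varphi_*\cF$ has dimension at most $\nu-h/2$, since $\dim Z=\nu$. Hence
$R\varphi_*\cF\in\pD^{\le2\nu-4c}$, and dually $R\varphi_*\cD\in\pD^{\ge4c}$. By (a) and
(b), the restriction map
$$
H^h(S_m,R\varphi_*\cD)\to H^h(S_{m+1},R\varphi_*\cD)
$$
is injective for $h<4c-m$. By proper base change, we conclude that
\begin{equation}\label{eq:inj}
H^h(Z,\cD)\to H^h(\Gamma,\cD|_\Gamma)\quad\text{is injective for }h<\kappa .
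\end{equation}

\emph{The cohomology of $\Gamma$.} Since $\cF$ is a sheaf and $\dim Z=\nu$, we have
$\cF\in\pD^{\le\nu}$, and so $\cD\in\pD^{\ge\nu}$. By (b),
$\cD|_\Gamma\in\pD^{\ge\nu-2c}$.

Let $\Gamma'$ be the closure of the set of points of $\Gamma$ where $\cD$ has nonzero
cohomology in some degree less than $\kappa$. That set is constructible and is defined
over the algebraic closure of $k_0(\cS)$. By Lemmas~\ref{lem-good}
and~\ref{lem-stalk}, and the finiteness of $\pi$, its points have transcendence degree
at most $\nu-2c-\kappa$ over this field. Hence $\dim\Gamma'\le\nu-2c-\kappa$.

By (c), we have $H^h_{\Gamma'}(\Gamma,\cD|_\Gamma)=0$ for $h<\kappa$. By the definition
of $\Gamma'$, we also have $H^h(\Gamma\setminus\Gamma',\cD|_\Gamma)=0$ for $h<\kappa$.
Therefore $H^h(\Gamma,\cD|_\Gamma)=0$ in this range. Together with~\eqref{eq:inj}, this
gives~\eqref{eq:dual} and hence~\eqref{eq:vanish}. Theorem~\ref{thm3} follows.

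\end{document}
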